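\documentclass[leqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\overline{\Sigma}}
\newcommand{\bD}{\overline{D}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Mean convex solitons of rigid motions]{Convexity and nonconvexity of mean convex solitons of rigid motions to the mean curvature flow in $\R^3$}
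\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, motivated by the convexity theorems of Spruck-Xiao and Xie-Yu, we determine when a complete mean convex surface in $\R^3$ that moves rigidly under the mean curvature flow is convex. More precisely, such a surface is either a convex translating soliton, or a nonconvex topological plane whose flow sweeps out one side of a minimal surface in the catenoid-helicoid family. Every member of this family occurs, exactly for the angular speeds at or above a positive critical value. In particular, the Spruck-Xiao theorem fails for every one-parameter group of rigid motions other than translations. For sufficiently fast screw motions, it fails even among properly embedded surfaces.
\end{abstract}
\maketitle

\section{Introduction}

The simplest eternal solutions of the mean curvature flow are those that move by a one-parameter group of isometries. In $\R^3$, such a group consists of translations, rotations or screw motions. A basic fact about translating surfaces is that mean convexity forces convexity. In this paper, we find out what becomes of this fact for the other rigid motions.

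Let $X$ be a Killing field on $\R^3$. A {\it soliton} of $X$ is a connected immersed surface $\Sigma$, with a global unit normal $\nu$ and mean curvature vector $H\nu$, such that
\begin{equation}\label{eq:soliton}
H=\la X,\nu\ra .
\end{equation}
The images of $\Sigma$ under the flow of $X$ then move by mean curvature. We call $\Sigma$ {\it mean convex} if $H>0$, and {\it convex} if both principal curvatures are nonnegative. If $X$ is constant, $\Sigma$ is a {\it translator}. Otherwise, after an isometry of $\R^3=\C\times\R$, we have
\begin{equation}\label{eq:X}
X=cY,\qquad Y(w,z)=(iw,b),\qquad c>0,\quad b\ge0 .
\end{equation}
Here $c$ is the {\it angular speed} and $b$ is the {\it pitch}. The flow of $Y$ is $\Phi_s(w,z)=(e^{is}w,z+bs)$. When $b=0$, the soliton is a {\it rotator}.

For translators, the convexity problem has been studied extensively. Spruck and Xiao \cite{SX} proved that every complete mean convex translator in $\R^3$ is convex. Together with the work of X.-J. Wang \cite{Wang}, this led to the classification of complete translating graphs by Hoffman-Ilmanen-Mart\'in-White \cite{HIMW}. In $\R^{n+1}$ with $n\ge3$, Spruck and Sun \cite{SS} obtained convexity for uniformly 2-convex translators, and Xie and Yu \cite{XY} removed the uniformity. Very recently, Chow and Zhu \cite{CZ} proved that entire translating graphs are convex for $n\le7$, while D\'avila-del Pino-Wei \cite{DPW} constructed nonconvex ones for $n\ge8$. There are also convexity theorems for self-shrinkers \cite{Huisken,CM} and for asymptotically conical self-expanders \cite{Smoczyk,XY}.

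Much less is known once the motion involves a rotation. Hungerb\"uhler and Smoczyk \cite{HS} studied solitons of general Killing fields and constructed rotating examples. Halldorsson classified the self-similar plane curves \cite{Hal1} and the helicoidal solitons in $\R^3$ \cite{Hal2}; the latter are at the same time translators. The work closest to ours is that of Mramor and Payne \cite{MP}, who constructed mean convex nonconvex ancient flows coming out of unstable minimal surfaces, including an eternal flow out of the catenoid (see also \cite{Mramor}). Their flows are not solitons. To our knowledge, no complete mean convex nonconvex solution of \eqref{eq:soliton} in $\R^3$ was known.

It turns out that such solutions exist, and that all of them come from one classical family of minimal surfaces. For $a,b\ge0$, not both zero, let $S_{a,b}$ be the minimal immersion of $\R^2$ given by
\begin{equation}\label{eq:F}
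F(\sigma,\theta)=\big(e^{i\theta}(a\cosh\sigma-ib\sinh\sigma),\ a\sigma+b\theta\big).
\end{equation}
It is invariant under $\Phi_s$. The surface $S_{0,b}$ is a helicoid, $S_{a,0}$ covers a catenoid, and the others are their associate surfaces. On the universal cover of the complement of the $z$-axis, write $w=re^{i\vphi}$ with $\vphi\in\R$, put $\zeta=z-b\vphi$, and define
\[
\Omega_{a,b}=\{r>a,\ |\zeta|<h_{a,b}(r)\},
\]
where
\begin{equation}\label{eq:h}
h_{a,b}(r)=\int_a^r\frac a\rho\sqrt{\frac{\rho^2+b^2}{\rho^2-a^2}}\,d\rho\quad\text{if } a>0,\qquad h_{0,b}=\frac{\pi b}2 .
\end{equation}
For $a>0$, this is the side of $S_{a,b}$ facing away from the axis. The domain $\Omega_{0,b}$ projects injectively onto one side of the helicoid, and we identify it with that subset of $\R^3$. In all cases $\overline\Omega_{a,b}$ is a complete flat manifold with boundary $S_{a,b}$.

We say that $\Sigma$ {\it sweeps out} $\Omega_{a,b}$ if it is the projection to $\R^3$ of the surface $\{\Psi=0\}$, where $\Psi\in C^\infty(\Omega_{a,b})$ satisfies $Y\Psi=1$ and tends to $-\infty$ at every point of $S_{a,b}$. The time slices $\{\Psi=ct\}$ of the flow then foliate $\Omega_{a,b}$. Our first main result needs no assumption on properness, curvature or area growth.

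\begin{thm}\label{thm:structure}
Let $\Sigma\subset\R^3$ be a complete immersed two-sided mean convex soliton of the Killing field \eqref{eq:X}. Then one of the following holds.
\begin{enumerate}
\item $b>0$, and $\Sigma$ is a bowl soliton, rotationally symmetric about the $z$-axis.
\item After a vertical translation, $\Sigma$ sweeps out $\Omega_{a,b}$ for some $a\ge0$ with $(a,b)\ne(0,0)$. In this case $\Sigma$ is diffeomorphic to $\R^2$ and is not convex, and its flow converges to $S_{a,b}$, locally smoothly in $\overline\Omega_{a,b}$, as $t\to-\infty$.
\end{enumerate}
\end{thm}

Our second main result says exactly when the nonconvex alternative occurs.

\begin{thm}\label{thm:existence}
For all $a,b\ge0$, not both zero, there is a number $c_*(a,b)$ with the following property. A complete mean convex soliton of $cY$ sweeping out $\Omega_{a,b}$ exists if and only if $c\ge c_*(a,b)$. Moreover, for an absolute constant $C_0$,
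\[
\sqrt{32/35}\ \le\ (a^2+b^2)\,c_*(a,b)\ \le\ C_0 .
\]
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}
\item Every nonconstant Killing field on $\R^3$ has complete mean convex solitons that are not convex.
\item The solitons of Theorem \ref{thm:existence} are properly embedded if $a=0$, embedded but not proper if $b=0$, and not embedded if $ab>0$. In particular, complete mean convex rotators exist, and each of them is an embedded plane spiraling onto a catenoid.
\item A complete mean convex soliton of any Killing field on $\R^3$ with uniformly bounded area ratios is a convex translator.
\end{enumerate}
\end{cor}

\begin{rmk}
For surfaces, mean convexity is the same as 2-convexity. Thus the case $a=0$ gives properly embedded, simply connected, 2-convex solitons that are not convex, in contrast with the results for translators in \cite{SX,SS,XY}.
\end{rmk}

\begin{rmk}
We determine the possible domains and show that the admissible speeds form a closed half-line. We do not compute $c_*$, and we do not decide whether the domain and the speed determine the soliton. The critical speed plays the role of the minimal speed of traveling fronts in \cite{KPP}, with $S_{a,b}$ as the unstable state.
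\end{rmk}

\begin{rmk}
Several ideas in the proofs come from earlier work. The analysis of a complete multigraph through its invariant limits follows Hauswirth-Rosenberg-Spruck \cite{HRS} and, for translators, Shahriyari \cite{Sha}. In the entire case we use White's area bound \cite{White} and pass to a blow-down, as Chow and Zhu \cite{CZ} do for translators. The logarithm of the distance to a mean convex boundary is a standard exhaustion function; see Harvey-Lawson \cite{HL}.
\end{rmk}

\section{Preliminaries}

In this section, we set up the notation and gather the tools for the two proofs. Equation \eqref{eq:soliton} with $X=cY$ is preserved by $\Phi_s$ and by vertical translations. We use this freely to bring base points into a bounded set.

\subsection{Mean convex solitons}
Along the mean curvature flow we have $\pa_tH=\Delta H+|A|^2H$, where $A$ is the second fundamental form. For a soliton, $H$ is constant along the orbits of $X$. Hence
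\begin{equation}\label{eq:H}
\Delta H+\la X,\na H\ra+|A|^2H=0 .
\end{equation}

\begin{lem}\label{lem:compact}
Let $X_j\to X$ be Killing fields, and let $\Sigma_j$ be mean convex solitons of $X_j$, each complete or compact with boundary. Suppose that the points $q_j\in\Sigma_j$ stay bounded in $\R^3$ and that their intrinsic distance to $\pa\Sigma_j$ tends to infinity. Then a subsequence of $(\Sigma_j,q_j)$ converges smoothly, as pointed immersions, to a complete soliton of $X$. The functions $H/H(q_j)$ converge to a positive solution of the linear equation \eqref{eq:H} on the limit. In particular, the limit has either $H>0$ or $H\equiv0$.
\end{lem}

\begin{proof}
Suppose that $|A|$ is uniformly bounded on each intrinsic ball $B_R(q_j)$. Then \eqref{eq:soliton} and the Schauder estimates bound all derivatives of $A$. The Harnack inequality for \eqref{eq:H} bounds $H/H(q_j)$ from above and below, and the lemma follows.

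If the bound fails for some $R$, let $p_j$ maximize $(2R-\dist(\cdot,q_j))|A|$ on $B_{2R}(q_j)$, and rescale about $p_j$ by $|A|(p_j)\to\infty$. The rescaled Killing fields tend to zero. By the previous paragraph, we obtain in the limit a complete two-sided nonflat minimal surface with a positive Jacobi field. Such a surface is stable, and hence flat by \cite{dCP,FCS}, a contradiction.
\end{proof}

\subsection{Invariant minimal surfaces}
Let $Q$ be the space of orbits of $\Phi_s$ in $\{Y\ne0\}$, with projection $\Pi$. If $b=0$, then $Q$ is the half-plane $\{(r,\zeta):r>0\}$. If $b>0$, then $Q=\C$ and $\Pi(w,z)=e^{-iz/b}w=re^{-i\zeta/b}$, so that $\zeta$ has period $2\pi b$. Multiplying the quotient metric by $|Y|^2=r^2+b^2$, we obtain the metric
\begin{equation}\label{eq:metric}
\tilde g=(r^2+b^2)\,dr^2+r^2d\zeta^2,\qquad\text{with Gauss curvature}\quad K=\frac1{(r^2+b^2)^2}>0 .
\end{equation}
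For $b>0$ this is a paraboloid of revolution. For $b=0$ it is complete on each set $\{r\ge r_0\}$ with $r_0>0$.

By the reduction of Hsiang and Lawson \cite{HsL}, an invariant surface is minimal if and only if its profile curve is a geodesic of $\tilde g$. A soliton with $H\equiv0$ is tangent to $Y$. If it is complete and $|Y|$ is bounded away from zero on it, its profile is therefore a complete geodesic, that is, one defined on all of $\R$.

Along a unit speed geodesic, $a=r^2|\dot\zeta|$ is constant. Integrating, we find that the complete geodesics are, up to translation in $\zeta$, the curves
\[
\Gamma_a=\{\zeta=\pm h_{a,b}(r),\ r\ge a\},\qquad (a,b)\ne(0,0).
\]
The curve $\Gamma_a$ is the profile of $S_{a,b}$. For $a>0$ it is transverse to $\pa_r$, and the real-valued lift of $\zeta$ runs monotonically through $\R$ along it. We write $D_{a,b}$ for the orbit space of $\Omega_{a,b}$. Then $(\bD_{a,b},\tilde g)$ is a complete half-plane with geodesic boundary.

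From \eqref{eq:F} one computes that the metric of $S_{a,b}$ is $(a^2+b^2)\cosh^2\sigma\,(d\sigma^2+d\theta^2)$, that $Y=\pa_\theta$ on $S_{a,b}$, and that
\begin{equation}\label{eq:N}
|A|^2=\frac{2\sech^4\sigma}{a^2+b^2},\qquad N=(e^{i\theta}\sech\sigma,\,-\tanh\sigma),
\end{equation}
where $N$ is the unit normal pointing into $\Omega_{a,b}$.

We shall need the following variant of the intersection theorem of Frankel \cite{Frankel}.

\begin{lem}\label{lem:frankel}
Let $\mN$ be a complete connected surface with $K>0$ and nonempty geodesic boundary. Then $\pa\mN$ is connected, and every complete geodesic of $\mN$ lies in $\pa\mN$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a boundary component and $\gamma$ a complete unit speed geodesic. If $\gamma$ meets $\Gamma$, it is tangent to $\Gamma$ and so lies in it. It thus suffices to rule out that $f(t)=\dist(\gamma(t),\Gamma)$ is positive on $\R$.

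Fix $t_0$ and take a shortest path from $\gamma(t_0)$ to $\Gamma$. Since small half-discs at the boundary are convex, this path is a geodesic. It ends orthogonally on $\Gamma$, so it meets $\pa\mN$ only at endpoints, and transversally. Let $\alpha$ be the component of $\gamma'(t_0)$ normal to the path. Vary the path with its endpoints moving along $\gamma$ and $\Gamma$, and with constant normal component $\alpha$ of the variation field. The lengths satisfy
\[
L(t)\ge f(t),\quad L(t_0)=f(t_0),\quad L'(t_0)^2=1-\alpha^2,\quad L''(t_0)=-\alpha^2\int K .
\]
Hence $f$ is concave. Being positive on $\R$, it is constant. Then $L$ has a minimum at $t_0$, which gives $\alpha^2=1$ and $L''(t_0)<0$, a contradiction.
\end{proof}

\subsection{Ancient flows}
Recall that the entropy of a flow $M_t$ is the supremum, over all times, centers $x_0$ and scales $\tau>0$, of $(4\pi\tau)^{-1}\int_{M_t}e^{-|x-x_0|^2/4\tau}$. The round cylinder has entropy $\sqrt{2\pi/e}$. The first of the two results below is a standard consequence of the monotonicity formula and the compactness theorem for Brakke flows.

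\begin{lem}\textup{\bf (Huisken \cite{Huisken}, Ilmanen \cite{Il1,Il2})}\label{lem:blowdown}
Let $M_t\subset\R^3$ be a smooth properly embedded ancient flow with uniformly bounded area ratios. Then, for some $\lambda_j\to0$, the area measures of $M^j_t=\lambda_jM_{t/\lambda_j^2}$ converge for every $t<0$ to a self-similarly shrinking family $\mu_t$. The measure $\mu_{-1}$ is the weight of an integral varifold with mean curvature vector $-x^\perp/2$, and the entropy of the flow equals $(4\pi)^{-1}\int e^{-|x|^2/4}d\mu_{-1}$.
\end{lem}

\begin{lem}\textup{\bf (Choi-Haslhofer-Hershkovits \cite[Theorem 1.2]{CHH})}\label{lem:CHH}
A smooth properly embedded ancient flow in $\R^3$ with entropy at most $\sqrt{2\pi/e}$ is a plane, a shrinking sphere, a shrinking cylinder, a bowl soliton, or an ancient oval.
\end{lem}

\section{Proof of Theorem \ref{thm:structure}}

Throughout this section, $\Sigma$ is as in Theorem \ref{thm:structure}. Since $\la Y,\nu\ra>0$, the surface is transverse to the orbits, and $p=\Pi|_\Sigma:\Sigma\to Q$ is a local diffeomorphism. We equip $\Sigma$ with the metric $p^*\tilde g$, which may be incomplete, and denote its metric completion by $\bS$.

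\begin{lem}\label{lem:axis}
If $b=0$, then $\inf_\Sigma r>0$.
\end{lem}

\begin{proof}
Otherwise, by Lemma \ref{lem:compact}, vertical translates of $\Sigma$ converge to a soliton through a point $o$ of the axis. As $Y(o)=0$, the limit has $H(o)=0$, and so $\la Y,\nu\ra\equiv0$. Differentiating at $o$ gives $\la D_eY,\nu\ra=0$ for all tangent vectors $e$. Since $DY$ is skew-symmetric, $D_\nu Y=0$, that is, $\nu(o)$ is vertical. Thus the limit crosses the axis transversally. Then $\Sigma$ meets the axis too, contrary to $H>0$.
\end{proof}

Hence, for every $b\ge0$, the map $p$ extends continuously to $\bS$.

\begin{lem}\label{lem:completion}
The space $\bS$ is a smooth complete surface with geodesic boundary $\bS\setminus\Sigma$, possibly empty, and $p:\bS\to Q$ is an isometric immersion.

Near each boundary point, $\Sigma$ is a graph $y=v(x,s)$ with $v_s\neq0$, where $(x,y)$ are coordinates on $Q$ and $Y=\pa_s$. The boundary is approached as $s\to+\infty$ or as $s\to-\infty$, and in this limit the graph converges smoothly to the invariant surface over the boundary geodesic.
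\end{lem}

\begin{proof}
Fix $\bar q\in\bS\setminus\Sigma$. First of all,
\begin{equation}\label{eq:Hto0}
H(q)\to0\quad\text{as } q\to\bar q .
\end{equation}
Indeed, suppose that $q_j\to\bar q$ and $H(q_j)$ stays away from zero. By Lemma \ref{lem:compact}, along a subsequence, neighborhoods of the $q_j$ project diffeomorphically onto balls of a fixed radius about $p(q_j)$. This is incompatible with $\bar q\notin\Sigma$.

Take $q_j\to\bar q$. By \eqref{eq:Hto0}, after applying suitable maps $\Phi_{s_j}$ and passing to a subsequence, $(\Sigma,q_j)$ converges to the invariant surface over a geodesic through $p(\bar q)$. Choose coordinates $(x,y)\in[-2,2]^2$ centered at $p(\bar q)$ in which an arc of this geodesic is $\{y=0\}$. Add a coordinate $s\in\R$ with $Y=\pa_s$. When $b=0$ it is multivalued, and so are the graphs below. There is $\eta>0$ with the following property.

\smallskip
\noindent $(*)$ {\it Suppose that $q\in\Sigma$ has coordinates $(0,y_1,s_1)$ and tangent plane $dy=\alpha\,dx+\beta\,ds$, where $|y_1|,|\alpha|,H(q)\le\eta$. Then $\Sigma$ contains a graph $y=v(x,s)$ through $q$, defined for $|x|\le1$ and $|s-s_1|\le1$, with $\|v\|_{C^2}\le1$.}

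\smallskip
\noindent For if not, we let $\eta\to0$ and apply Lemma \ref{lem:compact}. The limit is an invariant minimal surface tangent to $\{y=0\}$. It contains $\{y=0\}$ by the uniqueness of geodesics, and smooth convergence gives a contradiction.

Let $\eps\ll\eta^2$. Fix $j$ so large that $\dist(q_j,\bar q)\ll\eps$ and that $\Sigma$ contains a graph $y=v(x,s)$ through $q_j$ over $[-1,1]\times[s_0-1,s_0+1]$ with $\|v\|_{C^2}\le\eps/2$, where $s_0=s(q_j)$. Let $J\ni s_0$ be the maximal open interval such that this graph extends within $\Sigma$ over $[-1,1]\times J$, with
\[
\|v\|_{C^2}\le1\qquad\text{and}\qquad |v(0,s)|<\eps .
\]
Since $H>0$, we have $v_s\ne0$. So for $s\in J$, the function $u=v(\cdot,s)-v(\cdot,s_0)$ does not change sign. As $|u(0)|\le2\eps$ and $|u''|\le2$, Taylor's formula at $x=\pm\sqrt\eps$ gives $|u'(0)|\le3\sqrt\eps$. Hence $|v_x(0,s)|\le\eta$. By monotonicity in $s$, the point over $(0,s)$ lies within distance $C\eps$ of $\bar q$. So $H\le\eta$ there by \eqref{eq:Hto0}, if $\eps$ is small enough. Thus $(*)$ applies at all these points.

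Consequently, $|v(0,s)|\to\eps$ at any finite endpoint of $J$. At an infinite endpoint, $v(\cdot,s)$ converges monotonically. By Lemma \ref{lem:compact} the convergence is smooth, and the limit, being independent of $s$, is a geodesic.

The map $p$ therefore sends the interior $W$ of our graph diffeomorphically onto a region
\[
O=\{|x|<1,\ v_-(x)<y<v_+(x)\},\qquad v_-<v_+ .
\]
Each of the curves $y=v_\pm(x)$ either stays at coordinate distance at least $\eps/2$ from the origin, or is a geodesic approached only as $|s|\to\infty$. A compact path in $\Sigma$ that starts at $q_j$ and has length much less than $\eps$ cannot leave $W$, because $s$ stays bounded along it. So all points of $\Sigma$ close to $\bar q$ lie in $W$. Since $\bar q\notin\Sigma$, the origin is not in $O$, and it lies on exactly one geodesic side of $O$. Thus $p$ maps a neighborhood of $\bar q$ isometrically onto a geodesic half-disc, and the lemma follows.
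\end{proof}

\noindent{\it Proof of Theorem \ref{thm:structure}.} We distinguish two cases.

\subsection*{Case 1: empty boundary}
In this case $p$ is a covering of $Q$. By Lemma \ref{lem:axis} we have $b>0$, and $p$ is a diffeomorphism. Hence the surfaces $M_t=\Phi_{ct}(\Sigma)$ are the level sets of a smooth function $T$ on $\R^3$, with
\[
\nu=\frac{\na T}{|\na T|},\qquad H=\frac1{|\na T|}=-\operatorname{div}\nu .
\]
For any ball $B$ of radius $R$, the divergence theorem on $B\cap\{T<t\}$ gives $\operatorname{Area}(M_t\cap B)\le4\pi R^2$. Let $M_t^j$ and $\mu_t$ be as in Lemma \ref{lem:blowdown}. By the coarea formula,
\begin{equation}\label{eq:coarea}
\int_\R\int_{M^j_t}\chi H\,dt=\int_{\R^3}\chi\,dx\qquad\text{for all }\chi\in C_c(\R^3).
\end{equation}

Given $\beta,z_0\in\R$, choose $s_j\in\beta+2\pi\mathbb Z$ with $\lambda_jbs_j\to z_0$. The isometry $(w,z)\mapsto(e^{i\beta}w,z+\lambda_jbs_j)$ maps $M^j_t$ to $M^j_{t+\tau_j}$, where $\tau_j=\lambda_j^2s_j/c\to0$. So the measure $d\mu_t\,dt$ is invariant under all rotations about the axis and all vertical translations. By self-similarity, so is $\mu_{-1}$.

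The density of $\mu_{-1}$ is at least one on its support. Away from the axis, the support is therefore a locally finite union of coaxial cylinders. The shrinker equation forces each of them to have radius $\sqrt2$. Hence $\mu_t$ is the cylinder $\{r=\sqrt{-2t}\}$ with an integer multiplicity $m$, and $m\ge1$ because the entropy is at least one.

Let $\chi\ge0$ be nonzero and compactly supported away from the axis. By Allard's compactness theorem and the lower semicontinuity of the total first variation, we have $\int\chi|H|\,d\mu_t\le\liminf_j\int_{M^j_t}\chi H$ for every $t<0$. Fatou's lemma and \eqref{eq:coarea} now give
\[
m\int\chi\,dx=\int_{-\infty}^0\int\chi|H|\,d\mu_t\,dt\le\int\chi\,dx .
\]
So $m=1$, and the flow has entropy $\sqrt{2\pi/e}$. It is eternal and has $H>0$, so it is a bowl soliton by Lemma \ref{lem:CHH}.

If $V$ is the velocity of this bowl, then $X-V$ is tangent to it, and hence is a rotation about its axis. Comparing linear parts shows that the axis, and with it $V$, is vertical. Then $X-V=c(iw,0)$, so the axis is the $z$-axis. This is alternative (1).

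\subsection*{Case 2: nonempty boundary}
By \eqref{eq:metric} and Lemmas \ref{lem:frankel} and \ref{lem:completion}, the boundary of $\bS$ is a single complete geodesic $\Gamma$. After a vertical translation, $p\circ\Gamma$ is the curve $\Gamma_a$ for some $a$. We claim that the natural map $\bD_{a,b}\to Q$ lifts to a map
\[
\iota:\bD_{a,b}\to\bS
\]
which sends the interior into $\Sigma$ and the boundary bijectively onto $\Gamma$.

If $a=0$, then $\Gamma$ passes through a point over the vertex of $Q$. The geodesics issuing from that point into $\Sigma$ project to meridians which never meet $\Gamma_0$ again. They therefore extend indefinitely in $\Sigma$, and they define $\iota$.

If $a>0$, the lift of $\pa_r$ is transverse to $\Gamma$. So it points either inward all along $\Gamma$, or outward all along $\Gamma$. In the inward case, its integral curves starting on $\Gamma$ can never return to $\Gamma$. They exist for all larger values of $r$, and they define $\iota$.

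In the outward case, the integral curves of $-\pa_r$ starting on $\Gamma$ stay in $\Sigma$ until $r\to0$. By Lemma \ref{lem:axis}, this requires $b>0$. These curves are geodesics ending at points over the vertex, and the endpoints lie in $\Sigma$ because $r\ge a$ on $\Gamma$. They vary continuously in a discrete set, so they all equal one point $o$. Consider the two points of $\Gamma$ at which the lifted coordinate $\zeta$ equals $0$ and $2\pi b$. The geodesics from $o$ to these points have the same initial direction, and the second is longer. So the second meets $\Gamma$ before its endpoint, a contradiction. This proves the claim.

The map $\iota$ is a local isometry between complete surfaces, preserving interiors and boundaries. Hence it is a covering. Being bijective on the boundary, it is an isometry. Thus $\Sigma$ is diffeomorphic to $\R^2$, and it lifts to a surface in $\Omega_{a,b}$ that meets every orbit exactly once, transversally. Define $\Psi$ by $\Psi(\Phi_sq)=s$ for $q\in\Sigma$. Then $Y\Psi=1$ and $\nu=\na\Psi/|\na\Psi|$.

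By Lemma \ref{lem:completion} and the connectedness of $\Gamma$, either $\Psi\to+\infty$ at all points of $S_{a,b}$, or $\Psi\to-\infty$ at all of them. In the corresponding limit of $\tau$, the level sets $\{\Psi=\tau\}$ are, near any compact part of $S_{a,b}$, normal graphs $F+u_\tau N$ with $0<u_\tau\to0$ smoothly.

Suppose that $\Psi\to+\infty$. Then the mean curvature vectors of these graphs point toward $S_{a,b}$. Subtracting the minimal surface equation, we get $L_\tau u_\tau<0$, where the $L_\tau$ are linear elliptic operators converging smoothly to $\Delta+|A|^2$. So on any fixed bounded smooth domain, $-L_\tau$ has positive principal Dirichlet eigenvalue for large $\tau$. In the limit we find that $S_{a,b}$ is stable, which is impossible since it is not flat.

Therefore $\Psi\to-\infty$. Hence $\Sigma$ sweeps out $\Omega_{a,b}$, and its flow converges to $S_{a,b}$ as $t\to-\infty$. Since $S_{a,b}$ has negative Gauss curvature, $\Sigma$ is not convex. This is alternative (2), and Theorem \ref{thm:structure} is proved. \hfill$\Box$

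\section{Proof of Theorem \ref{thm:existence}}

A dilation by $\lambda$ replaces $(a,b,c)$ with $(\lambda a,\lambda b,\lambda^{-2}c)$. So in this section we assume that $a^2+b^2=1$, and we drop the subscripts from $S$, $\Omega$ and $D$. Functions on $D$ are identified with invariant functions on $\Omega$, and $C$ denotes absolute constants. We call $c>0$ {\it admissible} if some complete mean convex soliton of $cY$ sweeps out $\Omega$.

A function $\Psi$ with $Y\Psi=1$ has no critical points. Writing $\tr_P$ for the trace over a plane $P$, we define
\[
\mM\Psi=\tr_P\na^2\Psi,\qquad P=(\na\Psi)^\perp .
\]
With respect to $\nu=\na\Psi/|\na\Psi|$, the level sets have $H=-\mM\Psi/|\na\Psi|$ and $\la Y,\nu\ra=1/|\na\Psi|$. Thus they are mean convex solitons of $cY$ exactly when
\begin{equation}\label{eq:Psi}
\mM\Psi=-c .
\end{equation}

Put $\Theta=a^2\vphi+bz$. Its level sets are pieces of helicoids or planes, and $r>a$ on $\Omega$. Hence
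\begin{equation}\label{eq:Theta}
Y\Theta=1,\qquad \mM\Theta=0,\qquad|\na\Theta|\le1,\qquad|\na^2\Theta|\le C .
\end{equation}
Writing $\Psi=\Theta+U$ turns \eqref{eq:Psi} into a quasilinear equation for a function $U$ on $D$, with coefficients depending only on the point and on $\na U$. It is elliptic because $Y\notin P$.

We first construct the barriers. Let $d$ be the distance to $S$ in $\overline\Omega$. Fix a smooth nondecreasing function $\chi$ on $(0,\infty)$ that equals $\log t$ for $t\le1/10$ and is constant for $t\ge1/5$. Set $\ell=\chi(d)$.

\begin{lem}\label{lem:barrier}
The function $\ell$ is smooth and invariant on $\Omega$. There is an absolute constant $C_0$ such that
\[
\tr_P\na^2\ell\le C_0\quad\text{for every plane }P,\qquad\text{and}\qquad\mM(\Theta+\ell)>-C_0 .
\]
\end{lem}

\begin{proof}
Fix $t\in(0,1/4)$ and put $\alpha=a\cosh\sigma+t\sech\sigma$. By \eqref{eq:F} and \eqref{eq:N}, the point $F+tN$ has coordinates
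\begin{gather*}
r^2=\cosh^2\sigma+t^2\sech^2\sigma+2at-b^2,\qquad \vphi=\theta-\arctan\frac{b\sinh\sigma}\alpha,\\
\zeta=a\sigma-t\tanh\sigma+b\arctan\frac{b\sinh\sigma}\alpha .
\end{gather*}
Here $r$ is strictly increasing in $|\sigma|$, and $\zeta$ is odd in $\sigma$. Since $\alpha\le2\cosh\sigma$, for $\sigma>0$ we have $\zeta\ge(a+b^2/4-t)\tanh\sigma>0$. So the point determines $(\sigma,\theta)$. It follows that every point with $d<1/4$ has a unique nearest point on $S$. The principal curvatures of $S$ are $\pm\kappa$ with $\kappa\le1$, so $d$ is smooth there. Its Hessian has the eigenvalue $0$ in the direction $\na d$, and the further eigenvalues $-\kappa/(1-\kappa d)$ and $\kappa/(1+\kappa d)$. In particular,
\[
|\na^2d|\le C,\qquad|\Delta d|\le Cd .
\]

Where $d\ge1/10$ we have $|\na^2\ell|\le C$, and both inequalities are clear. Assume now that $d<1/10$. Let $P$ be a plane with unit normal $n$, and let $\eps$ be the length of the projection of $\na d$ to $P$. The component of $n$ orthogonal to $\na d$ also has length $\eps$. Hence
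\[
|\tr_P\na^2d|=|\Delta d-\na^2d(n,n)|\le C(d+\eps^2),
\]
and so
\begin{equation}\label{eq:trace}
\Big|\tr_P\na^2\ell+\frac{\eps^2}{d^2}\Big|\le C\Big(1+\frac{\eps^2}d\Big).
\end{equation}
The first inequality follows because $C/d-1/d^2\le C^2/4$.

For the second, take $P$ orthogonal to $\na\Theta+\na d/d$. Then $\na d$ and $-d\,\na\Theta$ have the same projection to $P$, so $\eps\le d$. Now \eqref{eq:Theta} and \eqref{eq:trace} give $|\mM(\Theta+\ell)|\le C$.
\end{proof}

The Hessian of $r^2$ has eigenvalues $2,2,0$. Therefore $f=\ell-(C_0+1)r^2$ satisfies
\begin{equation}\label{eq:f}
\tr_P\na^2f\le-1\qquad\text{for every plane }P .
\end{equation}
Moreover, $f$ tends to $-\infty$ at $\pa D$ and at infinity in $D$. Choose regular values $-k_j\to-\infty$ of $f$. The smooth relatively compact open sets $D_j=\{f>-k_j\}$ exhaust $D$.

\begin{lem}\label{lem:dirichlet}
For all $c>0$ and $\psi\in C^\infty(D)$, there is $U_j\in C^\infty(\bD_j)$ with $\mM(\Theta+U_j)=-c$ in $D_j$ and $U_j=\psi$ on $\pa D_j$.
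\end{lem}

\begin{proof}
For $\tau\in[0,1]$, consider the problem
\[
\mM(\Theta+U)=-\tau c\ \text{ in }D_j,\qquad U=\tau\psi\ \text{ on }\pa D_j .
\]
By \eqref{eq:Theta}, $U=0$ solves it for $\tau=0$. The linearized operator has no zeroth order term, so the set of $\tau$ for which it is solvable is open. By \cite[Theorem 13.7]{GT} and the Schauder estimates, closedness follows from a $C^1$ bound independent of $\tau\in(0,1]$.

Let $U^\pm=\tau\psi\pm\Lambda(f+k_j)$. By \eqref{eq:f}, for some large $\Lambda$ independent of $\tau$,
\[
\mM(\Theta+U^+)<-c,\qquad\mM(\Theta+U^-)>0\qquad\text{on }\bD_j .
\]
At an interior extremum of $U-U^\pm$, the two traces are taken over the same plane. It follows that $U^-\le U\le U^+$. This bounds $U$ on $\bD_j$ and $\na U$ on $\pa D_j$.

On the compact surface $\{\Theta+U=0\}$, equation \eqref{eq:H} shows that the positive function $H=\tau c/|\na(\Theta+U)|$ attains its minimum on the boundary. This gives the gradient bound on all of $\bD_j$.
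\end{proof}

The next lemma shows that limits of such solutions cannot degenerate.

\begin{lem}\label{lem:limit}
Let $c_j\to c>0$. Let $\Sigma_j\subset\Omega$ be mean convex solitons of $c_jY$, each complete or compact with boundary, through a fixed point $q\in\Omega$. If the intrinsic distance from $q$ to $\pa\Sigma_j$ tends to infinity, then $c$ is admissible.
\end{lem}

\begin{proof}
By Lemma \ref{lem:compact}, a subsequence converges to a complete soliton $\Sigma$ of $cY$, immersed in $\overline\Omega$ and passing through $q$. If $H\equiv0$, its profile is a complete geodesic of $\bD$ through an interior point. This contradicts Lemma \ref{lem:frankel}. So $H>0$, and by Lemma \ref{lem:completion} the completion $\bS$ is isometrically immersed in $\bD$.

We apply Lemma \ref{lem:frankel} to $\bD$ twice more. The boundary of $\bS$ is nonempty, since otherwise the geodesics through $q$ would be complete. Being a complete geodesic, this boundary is mapped onto $\pa D$. So we are in Case 2 of Section 3, with the given value of $a$, and a vertical translate of $\Sigma$ sweeps out $\Omega$.
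\end{proof}

\begin{lem}\label{lem:sub}
Let $c>0$. Suppose that $\psi\in C^\infty(D)$ tends to $-\infty$ at every point of $\pa D$ and satisfies $\mM(\Theta+\psi)>-c$. Then $c$ is admissible.
\end{lem}

\begin{proof}
Let $U_j$ be given by Lemma \ref{lem:dirichlet}. The function $U_j-\psi$ has no interior minimum, so $U_j\ge\psi$. Fix $q\in\Omega$. For large $j$, let $\Sigma_j$ be the component through $q$ of the level set of $\Theta+U_j$. By Lemma \ref{lem:limit}, it suffices to show that the distance from $q$ to $\pa\Sigma_j$ tends to infinity.

Suppose that, along a subsequence, $q$ is joined in $\Sigma_j$ to a point $q_j\in\pa\Sigma_j$ by a path of length at most $L$. Since $|\na\Theta|\le1$, we have
\[
\psi(q_j)=U_j(q_j)\ge U_j(q)-L\ge\psi(q)-L .
\]
On the other hand, $r(q_j)\le r(q)+L$ and $f(q_j)=-k_j\to-\infty$. So the projections of the $q_j$ accumulate at a point of $\pa D$, where $\psi\to-\infty$. This is a contradiction.
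\end{proof}

Finally, the instability of $S$ rules out small speeds.

\begin{lem}\label{lem:lower}
Every admissible $c$ satisfies $c^2\ge32/35$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:structure}, the surfaces $\Phi_s(\Sigma)$ converge to $S$ as $s\to-\infty$. By Lemma \ref{lem:compact}, equation \eqref{eq:H} then has a positive solution $e^W$ on $S$. In view of \eqref{eq:N}, this means that
\[
W_{\sigma\sigma}+W_{\theta\theta}+W_\sigma^2+W_\theta^2+c\cosh^2\sigma\,W_\theta+2\sech^2\sigma=0\qquad\text{on }\R^2 .
\]
Let $\phi=\phi(\sigma)$ be a nonzero smooth function with compact support, and put $m(\theta)=\int\phi^2W_\theta\,d\sigma$. Multiply the equation by $\phi^2$, integrate by parts in $\sigma$, and complete the squares. For $0<\delta<1$ we obtain
\[
m'+\frac{\delta\,m^2}{\int\phi^2}\le\int\Big(\phi'^2-2\phi^2\sech^2\sigma+\frac{c^2}{4(1-\delta)}\phi^2\cosh^4\sigma\Big)d\sigma .
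\]
If the right side were negative, $m$ would blow up at a finite value of $\theta$. So it is nonnegative. We let $\delta\to0$ and, by approximation, take $\phi=\sech^3\sigma$. For this choice,
\[
\int\phi'^2=\frac{48}{35},\qquad2\int\phi^2\sech^2\sigma=\frac{64}{35},\qquad\int\phi^2\cosh^4\sigma=2 .
\]
Hence $c^2/2\ge16/35$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:existence}.}
By Lemma \ref{lem:barrier}, we may apply Lemma \ref{lem:sub} with $\psi=\ell$. So $C_0$ is admissible.

Suppose that $c$ is admissible, with corresponding function $\Psi$, and that $c'>c$. Then $\mM\Psi=-c>-c'$. By Lemma \ref{lem:sub} with $\psi=\Psi-\Theta$, the speed $c'$ is admissible too.

Let $c_*$ be the infimum of the admissible speeds. By Lemma \ref{lem:lower}, $c_*\ge\sqrt{32/35}$. Every soliton sweeping out $\Omega$ can be moved by some $\Phi_s$ so as to pass through a given point of $\Omega$. Hence $c_*$ is admissible by Lemma \ref{lem:limit}. The admissible speeds therefore form the interval $[c_*,\infty)$, and Theorem \ref{thm:existence} is proved. \hfill$\Box$

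\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
(1) Given $b$ and $c$, choose $a$ so large that $(a^2+b^2)c\ge C_0$, and apply Theorems \ref{thm:existence} and \ref{thm:structure}.

(2) If $a=0$, then $\{\Psi=0\}$ is closed in $\R^3$, because $\Psi\to-\infty$ on the helicoid.

If $b=0$, then $\Sigma=\{\vphi=-U(r,z)\}$ for a function $U$ on $D_{a,0}$. It is embedded in $\R^3$, since $(r,z)$ determines the point. As $U\to-\infty$ at $\pa D_{a,0}$, it winds infinitely often and accumulates at every point of the catenoid. By Theorem \ref{thm:structure}, every complete mean convex rotator has this form.

If $ab>0$, the two branches of $\Gamma_a$ cross transversally in $Q$ where $h_{a,b}(r)=\pi b$. So $S_{a,b}$ has transverse self-intersections. These persist on $\Phi_s(\Sigma)$ for very negative $s$.

(3) For constant Killing fields this is the theorem of Spruck and Xiao \cite{SX}. Otherwise we must exclude alternative (2) of Theorem \ref{thm:structure}. In that case, a uniform bound on the area ratios would pass to the immersion $S_{a,b}$. But the part $\{|\sinh\sigma|\le R,\ |\theta|\le R\}$ of $S_{a,b}$ has area of order $R^3$, and it lies in a ball of radius of order $R$. \hfill$\Box$

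\end{document}
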